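\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\dirE}{\vec{E}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Av}{Av}

\title{Entropy and the birthday paradox for non-backtracking walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the first time $\tau$ at which the non-backtracking random walk (NBRW) revisits a vertex. Alon and Peres conjectured that $\tau$ is of order at most $\sqrt n$ on every $n$-vertex graph of minimal degree at least three, uniformly in the graph and in the starting edge. This was known for regular graphs of fixed degree. We prove the conjecture in full and determine the optimal constant. For $n^\epsilon\le k\le n^{1-\epsilon}$, we show that $\Pr[\tau>k]\le\exp(-(1-o(1))k^2/6n)$. Consequently $\E[\tau]\le(1+o(1))\sqrt{3\pi n/2}$. Random cubic graphs attain both bounds. The proof rests on the near-equality case of Jensen's inequality for the entropy of the NBRW.
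\end{abstract}

\section{Introduction}

\subsection{The Main Quantities}
Our aim is to bound a random time $\tau$ in terms of a graph parameter $N$. Throughout, $G=(V,E)$ is a simple graph on $n$ vertices whose degrees are all at least three. The non-backtracking random walk (NBRW) starts along a given directed edge, and then repeatedly moves to a uniformly chosen neighbor other than the one it came from.
\begin{itemize}
\item $\tau$ is the \emph{self-intersection time}: the first time the walk enters a vertex it has already visited.
\item $N$ is a weighted count of the vertices:
\[
N=N(G)=\sum_{v\in V}\frac{\deg(v)}{\deg(v)-2},\qquad\text{so that } n<N\le 3n .
\]
\end{itemize}
In the classical birthday problem, $k$ independent samples from a set of size $N$ are distinct with probability about $\exp(-k^2/2N)$. We show that, asymptotically, the NBRW never avoids repetitions better than such samples do.

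\subsection{Some Background}
Alon, Benjamini, Lubetzky and Sodin~\cite{ABLS} showed that on regular expanders of high girth, the vertices visited by the NBRW resemble independent samples. The following conjecture, recorded in~\cite{Dozier}, says that one side of the birthday paradox needs no such assumptions.

\begin{conjecture}[Alon--Peres]
For every $\delta>0$ there is $C=C(\delta)$ such that $\Pr[\tau>k]<\delta$ for every $n$-vertex graph of minimal degree at least three, every starting edge, and every $k>C\sqrt n$.
\end{conjecture}

Two recent papers made progress on this problem. Bencs, Goldberg, Jenssen, Jerrum, Pete, Regts and Yin~\cite{Bencs} proved that $\E[\tau]=O_\Delta(\sqrt n\log n)$ when the maximal degree is $\Delta$. They removed the logarithm for regular expanders of fixed degree, using the birthday paradox for Markov chains of Kim et al.~\cite{KMPT}, and asked whether $\E[\tau]=O(\sqrt n)$ always holds. Dozier~\cite{Dozier} proved the conjecture for $d$-regular graphs, with a constant $C$ that depends on $d$. These results leave open both irregular graphs, even with degrees three and four only, and regular graphs of growing degree.

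We use the entropy of the NBRW, as does the work of Eisner and Hoory~\cite{EH} on a different question. Jensen's inequality bounds the entropy rate of the NBRW by the logarithm of the growth rate of the universal cover, as in the Moore bound for irregular graphs~\cite{AHL}. Eisner and Hoory determine when equality holds. They show that equality produces a potential which is constant on the edges entering any vertex of degree at least three, and they then compare a path with its reversal.

A similar constancy holds approximately in our setting. The entropy of the position of the walk is at most $2\log n$, so at most steps it hardly grows. At such steps the law of the walk is nearly constant on the edges entering a typical vertex. Two walks that reach a common vertex therefore tend to arrive by different edges, and then one of them can be continued along the reversal of the other.

Closing a cycle by reversing a walk is also central in~\cite{Bencs} and in the excursion reversal argument of~\cite{Dozier}, which is the closest earlier work. Other borrowed techniques are credited where they are used.

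\subsection{Our Results}
The main result, Theorem~\ref{theorem:main}, states that for every starting edge,
\begin{equation}\label{eq:intro}
\Pr[\tau>k]\le\exp\left(-(1-o(1))\frac{k^2}{2N}\right)
\qquad\text{for } n^\epsilon\le k\le n^{1-\epsilon},
\end{equation}
where $\epsilon>0$ is fixed and the error term is uniform over all graphs. Since $N\le 3n$, this proves the Alon--Peres conjecture. It also answers the question of~\cite{Bencs}, in the form
\[
\E[\tau]\le(1+o(1))\sqrt{\pi N/2}\le(1+o(1))\sqrt{3\pi n/2}.
\]
The bounds in terms of $N$ are attained by random $d$-regular graphs for every fixed $d\ge3$. Hence random cubic graphs asymptotically maximize the self-intersection time, and the best constant in the conjecture tends to $\sqrt{6\log(1/\delta)}$ as $n\to\infty$.

Section~\ref{sect:prelim} fixes notation and proves the entropy growth inequality. Section~\ref{sect:main} contains the proof of~\eqref{eq:intro}, and Section~\ref{sect:sharp} shows that it is sharp. Section~\ref{sect:open} lists some remaining questions.

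\section{Preliminaries}\label{sect:prelim}

\subsection{The Non-Backtracking Random Walk}
Let $\dirE$ be the set of directed edges of $G$, so $|\dirE|\le n^2$. For $e\in\dirE$, write $h(e)$ for its head and $e'$ for its reversal. A \emph{successor} of $e$ is an edge $f\ne e'$ leaving $h(e)$.

\begin{definition}
The NBRW is the Markov chain $e_0,e_1,\ldots$ on $\dirE$ in which $e_{t+1}$ is a uniformly chosen successor of $e_t$. Its transition matrix is denoted by $\Pi$. We set $X_{-1}=h(e_0')$, $X_t=h(e_t)$ for $t\ge0$, and
\[
d_t=\deg(X_t),\qquad A_t=\{X_{-1},\ldots,X_t\},\qquad \tau=\min\{t\ge0: X_t\in A_{t-1}\}.
\]
\end{definition}

Thus $\tau>k$ means that $(e_0,\ldots,e_k)$ is a simple path, and $\tau<n$ always. An edge leaving $v$ is a successor of exactly $\deg(v)-1$ edges, so $\Pi$ is doubly stochastic.

We write $\one_e$ for the point mass at $e$, and $\|\cdot\|$ for the $\ell_1$ norm. For non-negative functions $F_1,F_2$ on $\dirE$, define
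\begin{equation}\label{eq:form}
\langle F_1,F_2\rangle_v=\frac1{\deg(v)-1}\sum_{\substack{e\ne f\\ h(e)=h(f)=v}}F_1(e)F_2(f),
\qquad
\langle F_1,F_2\rangle=\sum_{v\in V}\langle F_1,F_2\rangle_v .
\end{equation}
This symmetric form will give the weight of the walks obtained by following one walk and then the reversal of another.

\subsection{Entropy}
Logarithms are natural. We denote Shannon entropy by $H$ and relative entropy by $\KL$. Besides the chain rule for relative entropy, we use the following standard facts about distributions $p,q$ on a finite set, see~\cite{CT}.
\begin{itemize}
\item Pinsker's inequality: $\|p-q\|^2\le2\KL(p\,\|\,q)$.
\item If $p$ is supported on a set $B$, then $\KL(p\,\|\,q)\ge-\log q(B)$, with equality for $p=q(\cdot\mid B)$.
\item If $p$ is a random distribution with mean $q$, then
\begin{equation}\label{eq:jensen}
H(q)-\E[H(p)]=\E[\KL(p\,\|\,q)]\ge\tfrac12\E\|p-q\|^2 .
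\end{equation}
\end{itemize}

\subsection{Entropy Growth and Balanced Distributions}
Given a distribution $\nu$ on $\dirE$, let $\overline\nu(e)$ be the average of $\nu$ over the edges entering $h(e)$. Then $\overline\nu$ is also a distribution, and $\overline\nu(e)$ depends only on $h(e)$. The next lemma is our quantitative counterpart of the constancy of the potential in~\cite{EH}.

\begin{lemma}\label{lemma:growth}
Every distribution $\nu$ on $\dirE$ satisfies $H(\nu\Pi)-H(\nu)\ge\frac18\|\nu-\overline\nu\|^2$.
\end{lemma}

\begin{proof}
Let $w_v$ be the $\nu$-mass of the edges entering $v$. It equals the $\nu\Pi$-mass of the edges leaving $v$. Suppose $w_v>0$, and number the $d=\deg(v)$ edges at $v$. Let $x_v$ and $x_v^*$ be the distributions on $\{1,\ldots,d\}$ obtained by normalizing $\nu$ on the incoming edges and $\nu\Pi$ on the outgoing edges. Then
\[
H(\nu\Pi)-H(\nu)=\sum_v w_v\bigl(H(x_v^*)-H(x_v)\bigr).
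\]
Since $x_v^*(i)=(1-x_v(i))/(d-1)$, the distribution $x_v^*$ is the mean of the $d-1$ non-trivial cyclic shifts of $x_v$. Moreover $\|x_v^*-u_v\|=\|x_v-u_v\|/(d-1)$, where $u_v$ is uniform on $\{1,\ldots,d\}$. As $d\ge3$, the triangle inequality shows that each shift is at distance at least $\frac12\|x_v-u_v\|$ from $x_v^*$. So~\eqref{eq:jensen} gives $H(x_v^*)-H(x_v)\ge\frac18\|x_v-u_v\|^2$. Finally,
\[
\sum_v w_v\|x_v-u_v\|^2\ge\Bigl(\sum_v w_v\|x_v-u_v\|\Bigr)^2=\|\nu-\overline\nu\|^2. \qedhere
\]
\end{proof}

\noindent
Entropies on $\dirE$ lie in $[0,2\log n]$, so summing over time gives:

\begin{corollary}\label{cor:balance}
For every $e\in\dirE$ we have $\sum_{r\ge0}\bigl\|\one_e\Pi^r-\overline{\one_e\Pi^r}\bigr\|^2\le16\log n$.
\end{corollary}

\section{The Main Theorem}\label{sect:main}

\begin{theorem}\label{theorem:main}
For every $0<\epsilon<1/2$ there is $n_0$ with the following property. Let $G$ be a graph on $n\ge n_0$ vertices with minimal degree at least three. Then for every starting edge and every integer $k$ with $n^\epsilon\le k\le n^{1-\epsilon}$,
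\[
\Pr[\tau>k]\le\exp\left(-(1-\epsilon)\frac{k^2}{2N(G)}\right).
\]
\end{theorem}

\begin{corollary}\label{cor:AP}
The Alon--Peres conjecture holds. Moreover, uniformly in the graph and the starting edge, $\E[\tau]\le(1+o(1))\sqrt{\pi N/2}$ as $n\to\infty$.
\end{corollary}

The proof studies the walk conditioned on $\tau>k$. In Subsection~\ref{subsect:price} we bound the cost of this conditioning from below by the probabilities that short, unconditioned continuations of the path hit its past. In Subsection~\ref{subsect:glue} we bound these probabilities using the form~\eqref{eq:form}. The bound involves the degree of the vertex that is hit, and in Subsection~\ref{subsect:scale} we find a time scale on which these degrees can be averaged. Subsection~\ref{subsect:forecast} shows that continuations from nearby times have almost the same law, and that this law is nearly balanced. The Cauchy--Schwarz inequality then completes the proof in Subsection~\ref{subsect:proof}.

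Fix $\epsilon$, and put $\eta=\epsilon/10$. All asymptotic notation below refers to $n\to\infty$, uniformly in $G$, $e_0$ and $k$. Let
\[
K=-\log\Pr[\tau>k].
\]
We must show that $K\ge(1-\epsilon)k^2/2N$. Since $N>n$, we may assume that
\begin{equation}\label{eq:Ksmall}
K\le k^2/n\le k\,n^{-\epsilon}.
\end{equation}
Let $\mu$ be the law of $\gamma=(e_0,\ldots,e_k)$ conditioned on $\tau>k$. Write $\E_\mu$ for expectation under $\mu$, and $\F_t$ for the $\sigma$-field generated by $e_0,\ldots,e_t$. From now on $X_t$, $d_t$ and $A_t$ refer to the simple path $\gamma$.

\subsection{The price of staying simple}\label{subsect:price}

Let $1\le L\le k$ be an integer, to be chosen in Subsection~\ref{subsect:scale}. Given $\gamma$ and $0\le t\le k-L$, a \emph{fresh walk from time $t$} is an unconditioned NBRW $f_0,f_1,\ldots,f_L$ with $f_0=e_t$. Define two $\F_t$-measurable quantities:
\begin{itemize}
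\item $p_t$ is the probability that $h(f_i)\in A_t$ for some $1\le i\le L$.
\item $\zeta_t$ is the $\ell_1$ distance between the law of $(f_1,\ldots,f_L)$ and the law of $(e_{t+1},\ldots,e_{t+L})$ under $\mu$ given $\F_t$.
\end{itemize}
Under $\mu$ the walk does not return to $A_t$, so $p_t\le\zeta_t$.

\begin{lemma}\label{lemma:price}
We have $\sum_{t=0}^{k-L}\E_\mu[p_t]\le LK$ and $\sum_{t=0}^{k-L}\E_\mu[\zeta_t^2]\le2LK$.
\end{lemma}

\begin{proof}
The relative entropy of $\mu$ with respect to the unconditioned law is $K$. By the chain rule $K=\sum_{i=1}^k\theta_i$, where
\[
\theta_i=\E_\mu\KL\bigl(\mu(e_i\in\cdot\mid\F_{i-1})\,\big\|\,\Pi(e_{i-1},\cdot)\bigr)\ge0 .
\]
Let $\kappa_t$ be the relative entropy of the conditional law of $(e_{t+1},\ldots,e_{t+L})$ given $\F_t$ with respect to the law of $(f_1,\ldots,f_L)$. The chain rule also gives $\E_\mu[\kappa_t]=\theta_{t+1}+\cdots+\theta_{t+L}$, so $\sum_t\E_\mu[\kappa_t]\le LK$.

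The conditional law is supported on continuations that avoid $A_t$. Hence $\kappa_t\ge-\log(1-p_t)\ge p_t$. By Pinsker's inequality, $\zeta_t^2\le2\kappa_t$.
\end{proof}

\subsection{Gluing a walk to a reversed walk}\label{subsect:glue}

In this subsection $\gamma$ is fixed. For the fresh walk from time $t$ and $1\le a\le L$, let
\begin{align*}
\pi_{t,t+a}(e)&=\Pr[f_a=e],\\
\psi_{t,t+a}(e)&=\Pr[f_a=e\text{ and }h(f_1),\ldots,h(f_a)\notin A_t].
\end{align*}
Thus $\pi_{t,t+a}=\one_{e_t}\Pi^a$ and $\|\pi_{t,t+a}-\psi_{t,t+a}\|\le p_t$.

We split the event of hitting $A_t$ according to the \emph{oldest} vertex of $\gamma$ that is hit. Decompositions of this kind are familiar from the theory of intersections of random walks~\cite{Lawler}. For $0\le s<t$ and $1\le j\le L$, let $q(s,t,j)$ be the probability that the fresh walk from time $t$ satisfies
\begin{equation}\label{eq:event}
\begin{gathered}
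h(f_1),\ldots,h(f_{j-1})\notin A_s,\qquad h(f_j)=X_s,\\
h(f_{j+1}),\ldots,h(f_L)\notin A_{s-1}.
\end{gathered}
\end{equation}
On this event, $s$ is the least index of a vertex of $\gamma$ visited in steps $1,\ldots,L$, and $j$ is the first step at which that vertex is visited. These events are therefore disjoint, and
\begin{equation}\label{eq:disjoint}
p_t\ge\sum_{s=0}^{t-1}\sum_{j=1}^Lq(s,t,j).
\end{equation}

\begin{lemma}\label{lemma:glue}
Let $0\le s<t\le k-L$, and let $a,b\ge1$ with $a+b\le L$. Then
\[
q(s,t,a+b)\ge(d_s-2)\,(1-2p_s)_+\,\langle\psi_{s,s+b},\psi_{t,t+a}\rangle .
\]
\end{lemma}

\begin{proof}
Let $P=(f_1,\ldots,f_a)$ be a non-backtracking continuation of $e_t$ whose heads avoid $A_t$. Let $P^*=(g_1,\ldots,g_b)$ be a non-backtracking continuation of $e_s$ whose heads avoid $A_s$. Denote by $\Pr[P]$ and $\Pr[P^*]$ their probabilities for the respective fresh walks. Suppose that $h(f_a)=h(g_b)=v$ and $f_a\ne g_b$. Then
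\[
(f_1,\ldots,f_a,g_b',\ldots,g_1')
\]
is a non-backtracking continuation of $e_t$. It ends at $X_s$, and its earlier heads avoid $A_s$, because $A_s\subseteq A_t$. Its probability is
\[
\Pr[P]\cdot\frac1{\deg(v)-1}\prod_{i=1}^{b-1}\frac1{\deg(h(g_i))-1}
=\frac{d_s-1}{\deg(v)-1}\,\Pr[P]\Pr[P^*].
\]
Different pairs $(P,P^*)$ give different continuations. Their total probability is therefore $(d_s-1)\langle\psi_{s,s+b},\psi_{t,t+a}\rangle$.

It remains to account for the last condition in~\eqref{eq:event}, which is void if $a+b=L$. For a successor $g$ of $e_s$, let $p_s(g)$ be the probability that the fresh walk from time $s$ hits $A_s$ in steps $1,\ldots,L$, given that its first step is $g$. Then $\sum_gp_s(g)=(d_s-1)p_s$. After $g_1'$, the walk moves to each of the $d_s-2$ successors $g\ne g_1$ of $e_s$ with probability $1/(d_s-1)$. So the last condition has conditional probability at least
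\[
\sum_{g\ne g_1}\frac{1-p_s(g)}{d_s-1}\ge\frac{d_s-2}{d_s-1}-p_s\ge\frac{d_s-2}{d_s-1}\,(1-2p_s).
\]
This probability is also non-negative. Multiplying the two estimates proves the lemma.
\end{proof}

\subsection{Choosing a time scale}\label{subsect:scale}

Set $M=\lceil\log^2n\rceil$ and $Q=\lceil(\log\log n)^2\rceil$, so that $M^{3Q}=n^{o(1)}$. Let $k_0$ be the largest multiple of $M^{3Q}$ not exceeding $k$. We will choose $\ell=M^{3i+1}$ for some $0\le i<Q$, and then put
\[
L=(2M+3)\ell,\qquad \U=\{u\in\ell\mathbb Z:\ \ell\le u\le k_0-2L\},\qquad \cR=[\ell,(M+1)\ell).
\]
All intervals of times are intervals of integers. Since $k\ge n^\epsilon$, every such choice satisfies
\begin{equation}\label{eq:sizes}
L=n^{o(1)},\qquad \ell\,|\U|=(1-o(1))k,\qquad |\cR|=M\ell=(1-o(1))L/2 .
\end{equation}
We write $\Av_u$ and $\Av_{u,r}$ for averages over $\U$ and over $\U\times\cR$. Define
\begin{align*}
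D_u&=\min\Bigl\{\frac1\ell\sum_{s\in S}(d_s-2):\ S\subseteq[u-\ell,u),\ |S|\ge(1-\eta)\ell\Bigr\},\\
Y_x&=\frac1\ell\sum_{s\in[x,x+\ell)}\frac1{d_s-2}.
\end{align*}
Thus $D_u$ is a trimmed arithmetic mean of $d_s-2$, and it is $\F_u$-measurable, while $1/Y_x$ is a harmonic mean. At a suitable scale, the first is typically not much smaller than the second, even though the two are taken over different intervals. We find this scale by the usual entropy increment argument, as in~\cite{Tao}.

\begin{lemma}\label{lemma:scale}
There is a non-random choice of $\ell$ such that, uniformly in $0\le r\le L$,
\[
\Av_u\E_\mu\min(1,D_uY_{u+r})\ge1-3\eta-o(1).
\]
\end{lemma}

\begin{proof}
Define the \emph{class} of a time $s$ to be $\lfloor\eta^{-1}\log(d_s-2)\rfloor$. There are at most $J=1+\eta^{-1}\log n$ possible classes. For an interval $I$, let $\sigma(I)$ be the distribution of the class of a uniformly chosen $s\in I$.

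For $0\le i\le Q$, partition $[0,k_0)$ into consecutive blocks of length $M^{3i}$, and let $B_i(x)$ be the block containing $x$. Put
\[
H_i=\frac1{k_0}\sum_{x<k_0}\E_\mu H\bigl(\sigma(B_i(x))\bigr)\in[0,\log J].
\]
Choose $i<Q$ with $H_{i+1}-H_i\le(\log J)/Q=o(1)$, and let $\ell=M^{3i+1}$. Call the blocks of levels $i$ and $i+1$ \emph{fine} and \emph{coarse}. Their lengths are $\ell/M$ and $M^2\ell$. The distribution of a coarse block is the mean of those of its fine blocks, so~\eqref{eq:jensen} yields
\begin{equation}\label{eq:xi}
\sum_{x<k_0}\E_\mu[\xi(x)]=o(k),\qquad\text{where }\xi(x)=\|\sigma(B_i(x))-\sigma(B_{i+1}(x))\|.
\end{equation}

An interval $I$ of length $\ell$ is a union of fine blocks and at most $\ell/M$ further points. If it lies in a coarse block $B$, then
\[
\|\sigma(I)-\sigma(B)\|\le\frac1\ell\sum_{x\in I}\xi(x)+\frac2M .
\]
Fix $r$, and write $I_u=[u-\ell,u)$ and $I_u^*=[u+r,u+r+\ell)$. These two intervals lie in a common coarse block for all but an $O(1/M)$ fraction of $u\in\U$. Each of the families $(I_u)$ and $(I_u^*)$ consists of disjoint subintervals of $[0,k_0)$. Hence~\eqref{eq:xi} gives
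\begin{equation}\label{eq:sigma}
\Av_u\E_\mu\|\sigma(I_u)-\sigma(I_u^*)\|=o(1).
\end{equation}

Let $S$ attain the minimum in $D_u$. Let $\sigma_0(j)$ be the number of times of class $j$ in $S$ divided by $\ell$, and let $\sigma^*=\sigma(I_u^*)$. The overlap $\omega=\sum_j\min(\sigma_0(j),\sigma^*(j))$ lies in $[0,1]$ and is at least $1-\eta-\frac12\|\sigma(I_u)-\sigma^*\|$. By Cauchy--Schwarz,
\begin{align*}
D_uY_{u+r}&\ge\Bigl(\sum_j\sigma_0(j)e^{\eta j}\Bigr)\Bigl(\sum_j\sigma^*(j)e^{-\eta(j+1)}\Bigr)\ge e^{-\eta}\omega^2\\
&\ge2\omega-1-\eta\ge1-3\eta-\|\sigma(I_u)-\sigma^*\| .
\end{align*}
The last expression is at most one, so the lemma follows from~\eqref{eq:sigma}.
\end{proof}

We fix this $\ell$, and with it $L$, $\U$ and $\cR$. Lemma~\ref{lemma:price}, together with~\eqref{eq:Ksmall} and~\eqref{eq:sizes}, gives
\begin{equation}\label{eq:zeta}
\sum_{t=0}^{k-L}\E_\mu[\zeta_t]\le\sqrt{2kLK}\le k\sqrt{2Ln^{-\epsilon}}=o(|\U|).
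\end{equation}

\subsection{Nearby times give the same forecast}\label{subsect:forecast}

For $u\in\U$, $r\in\cR$ and $s$ in the window $W_u=[u-\ell,u+\ell)$, define
\begin{align*}
y^{u,r}&=\tfrac12\bigl(\overline{\pi_{u,u+r}}+\overline{\pi_{u,u+r+1}}\bigr),\\
\Psi^{u,r}_s&=\tfrac12(1-2p_s)_+\bigl(\psi_{s,u+r}+\psi_{s,u+r+1}\bigr),\\
\Delta^{u,r}&=\frac1\ell\sum_{s\in W_u}\|y^{u,r}-\Psi^{u,r}_s\| .
\end{align*}
These are well defined, since $0\le s\le k-L$ and $1\le u+r-s<L$. We average two consecutive times so that gluing produces walks of both parities. Note that $y^{u,r}$ is a distribution whose value at $e$ depends only on $h(e)$.

By Corollary~\ref{cor:balance} and Cauchy--Schwarz, for every $\gamma$ and for $\iota\in\{0,1\}$,
\begin{equation}\label{eq:balanced}
\Av_{u,r}\bigl\|\pi_{u,u+r+\iota}-\overline{\pi_{u,u+r+\iota}}\bigr\|\le\sqrt{\frac{16\log n}{M\ell}}=o(1).
\end{equation}
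The next lemma adapts the entropy method for the Liouville property~\cite{KV,BDKY} to the conditioned walk.

\begin{lemma}\label{lemma:forecast}
$\Av_{u,r}\E_\mu[\Delta^{u,r}]=o(1)$.
\end{lemma}

\begin{proof}
For $0\le s,T\le k$, let $\mu_{s,T}$ be the law of $e_T$ under $\mu$ given $\F_s$, and let $\Gamma_T(s)=\E_\mu H(\mu_{s,T})\in[0,2\log n]$. The sequence $\mu_{s,T}$ is a martingale in $s$. By~\eqref{eq:jensen}, the function $\Gamma_T$ is non-increasing, and for $s\in W_u$,
\[
\E_\mu\|\mu_{u,T}-\mu_{s,T}\|^2\le2\bigl(\Gamma_T(u-\ell)-\Gamma_T(u+\ell)\bigr).
\]
For fixed $T$, the right hand side telescopes, and its sum over $u\in\U$ is at most $8\log n$. There are at most $k$ relevant values of $T$, while $|\U||\cR|=(1-o(1))kM$. Hence, for $\iota\in\{0,1\}$,
\begin{equation}\label{eq:forget}
\Av_{u,r}\frac1\ell\sum_{s\in W_u}\E_\mu\|\mu_{u,u+r+\iota}-\mu_{s,u+r+\iota}\|=O\Bigl(\sqrt{\frac{\log n}M}\Bigr)=o(1).
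\end{equation}

Whenever $1\le T-s\le L$, we have $\|\pi_{s,T}-\mu_{s,T}\|\le\zeta_s$ and
\[
\|\pi_{s,T}-(1-2p_s)_+\psi_{s,T}\|\le3p_s\le3\zeta_s .
\]
So for $T=u+r+\iota$ and $s\in W_u$,
\[
\|\overline{\pi_{u,T}}-(1-2p_s)_+\psi_{s,T}\|\le\|\overline{\pi_{u,T}}-\pi_{u,T}\|+\zeta_u+\|\mu_{u,T}-\mu_{s,T}\|+4\zeta_s .
\]
Each time belongs to at most two windows. The lemma now follows from~\eqref{eq:zeta}, \eqref{eq:balanced} and~\eqref{eq:forget}.
\end{proof}

Next we restate Lemma~\ref{lemma:scale} in terms of a fixed weight on the edges. Let
\[
c(e)=\frac1\ell\sum_{i=0}^{\ell-1}\sum_{f\in\dirE}\frac{\Pi^i(e,f)}{\deg(h(f))-2}>0 .
\]
Since $\Pi$ is doubly stochastic,
\begin{equation}\label{eq:csum}
\sum_{e\in\dirE}c(e)=\sum_{f\in\dirE}\frac1{\deg(h(f))-2}=N .
\end{equation}

\begin{lemma}\label{lemma:weight}
$\Av_{u,r}\E_\mu\sum_e y^{u,r}(e)\min(1,D_uc(e))\ge1-3\eta-o(1)$.
\end{lemma}

\begin{proof}
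Fix $\gamma$, $u$, and $a\in\{r,r+1\}$ with $r\in\cR$. Note that $a+\ell-1\le L$. For the fresh walk from time $u$, let $Y^*$ be the average of $1/(\deg(h(f_i))-2)$ over $a\le i<a+\ell$. The conditional mean of $Y^*$ given $f_a$ is $c(f_a)$. Therefore
\begin{align*}
\sum_e\pi_{u,u+a}(e)\min(1,D_uc(e))&\ge\E\min(1,D_uY^*)\\
&\ge\E_\mu\bigl[\min(1,D_uY_{u+a})\mid\F_u\bigr]-\zeta_u ,
\end{align*}
where $\E$ is taken over the fresh walk. The first inequality is Jensen's. The second follows from the definition of $\zeta_u$, since $D_u$ is $\F_u$-measurable. Take $\E_\mu$ and average over $u$, $r$ and $a$. Then apply Lemma~\ref{lemma:scale}, \eqref{eq:zeta} and~\eqref{eq:balanced}.
\end{proof}

\subsection{Completing the proof}\label{subsect:proof}

For $r\in\cR$, define
\[
Z_r=\sum_{\substack{u,w\in\U\\ u\le w}}\ \sum_{s\in[u-\ell,u)}\ \sum_{t\in[w,w+\ell)}(d_s-2)\,\langle\Psi^{u,r}_s,\Psi^{w,r}_t\rangle .
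\]
We bound these sums from above and from below. Both bounds hold for every simple path $\gamma$.

\begin{lemma}\label{lemma:upper}
$2\sum_{r\in\cR}Z_r\le\sum_{t=0}^{k-L}p_t$.
\end{lemma}

\begin{proof}
Each pair $(s,t)$ occurring in $Z_r$ has $s<t$ and determines $u$ and $w$. Fix such a pair, and let $j_r=(u+r-s)+(w+r-t)$. Then $j_r+2\le2r+\ell+2\le L$. By Lemma~\ref{lemma:glue},
\[
(d_s-2)\langle\Psi^{u,r}_s,\Psi^{w,r}_t\rangle\le\tfrac14\bigl(q(s,t,j_r)+2q(s,t,j_r+1)+q(s,t,j_r+2)\bigr).
\]
Since $j_{r+1}=j_r+2$, the sum of the right hand side over $r\in\cR$ is at most $\frac12\sum_jq(s,t,j)$. Now sum over $s$ and $t$, and use~\eqref{eq:disjoint}.
\end{proof}

\begin{lemma}\label{lemma:lower}
Let $m^{u,r}=\sum_e y^{u,r}(e)\min(1,D_uc(e))-\eta^{-2}\Delta^{u,r}$. Then
\[
Z_r\ge(1-3\eta)\frac{\ell^2}{2N}\Bigl(\sum_{u\in\U}m^{u,r}\Bigr)_+^2 .
\]
\end{lemma}

\begin{proof}
We drop $r$ from the superscripts. For $s\in W_u$, define the deficiency
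\[
\alpha^u_s(e)=\bigl(1-\Psi^u_s(e)/y^u(e)\bigr)_+\in[0,1],
\]
taken to be zero if $y^u(e)=0$. Let $\beta^u_s(v)$ be its average over the edges entering $v$. Call a vertex $v$ \emph{good for $u$} if $\beta^u_s(v)\le\eta$ for all but at most $\eta\ell$ times $s\in W_u$.

Since $y^u(e)$ depends only on $h(e)$,
\[
\sum_ey^u(e)\sum_{s\in W_u}\beta^u_s(h(e))=\sum_{s\in W_u}\sum_e\bigl(y^u(e)-\Psi^u_s(e)\bigr)_+\le\ell\Delta^u .
\]
If $h(e)$ is not good for $u$, the inner sum on the left exceeds $\eta^2\ell$. Such edges therefore have $y^u$-mass at most $\eta^{-2}\Delta^u$. So the function
\[
z^u(e)=\begin{cases}y^u(e)\min(1,D_uc(e)),&\text{if $h(e)$ is good for $u$,}\\0,&\text{otherwise}\end{cases}
\]
satisfies $\|z^u\|\ge m^{u,r}$.

For $s\in W_u$ and $t\in W_w$ we have
\[
\Psi^u_s(e)\Psi^w_t(f)\ge y^u(e)y^w(f)\bigl(1-\alpha^u_s(e)-\alpha^w_t(f)\bigr).
\]
Summing over the ordered pairs of distinct edges entering $v$ gives
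\[
\langle\Psi^u_s,\Psi^w_t\rangle_v\ge\bigl(1-\beta^u_s(v)-\beta^w_t(v)\bigr)\sum_{h(e)=v}y^u(e)y^w(e).
\]
Suppose that $v$ is good for both $u$ and $w$. Keep only the times $s\in[u-\ell,u)$ with $\beta^u_s(v)\le\eta$ and the times $t\in[w,w+\ell)$ with $\beta^w_t(v)\le\eta$. At least $(1-\eta)\ell$ times of each kind are kept, and the discarded terms are non-negative. By the definition of $D_u$,
\begin{align*}
\sum_{s\in[u-\ell,u)}\ \sum_{t\in[w,w+\ell)}(d_s-2)\langle\Psi^u_s,\Psi^w_t\rangle_v
&\ge(1-3\eta)\,\ell^2D_u\sum_{h(e)=v}y^u(e)y^w(e)\\
&\ge(1-3\eta)\,\ell^2\sum_{h(e)=v}\frac{z^u(e)z^w(e)}{c(e)},
\end{align*}
where the last step uses $z^u\le D_uc\,y^u$ and $z^w\le y^w$. For any other $v$ the last expression vanishes, so it is a valid lower bound at every vertex. Summing over $v$ and over $u\le w$, we get
\[
Z_r\ge(1-3\eta)\frac{\ell^2}2\sum_{e\in\dirE}\frac{\bigl(\sum_uz^u(e)\bigr)^2}{c(e)}
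\ge(1-3\eta)\frac{\ell^2}{2N}\Bigl(\sum_u\|z^u\|\Bigr)^2,
\]
by Cauchy--Schwarz and~\eqref{eq:csum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
As $\eta$ is fixed, Lemmas~\ref{lemma:forecast} and~\ref{lemma:weight} give
\[
\Av_{u,r}\E_\mu[m^{u,r}]\ge1-3\eta-o(1).
\]
Combine Lemmas~\ref{lemma:price}, \ref{lemma:upper} and~\ref{lemma:lower}, and use the convexity of $x\mapsto x_+^2$:
\[
LK\ge2\sum_{r\in\cR}\E_\mu[Z_r]\ge(1-3\eta)\,\frac{|\cR|\,\ell^2|\U|^2}{N}\,\bigl(1-3\eta-o(1)\bigr)^2 .
\]
By~\eqref{eq:sizes}, it follows that $K\ge(1-9\eta-o(1))k^2/2N$. Since $\eta=\epsilon/10$, this is at least $(1-\epsilon)k^2/2N$ for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AP}]
Let $0<\delta<1$ and $k=\lfloor\sqrt{8n\log(1/\delta)}\rfloor+1$. There is $n_1=n_1(\delta)$ such that for $n\ge n_1$, Theorem~\ref{theorem:main} applies with $\epsilon=1/4$. It gives $\Pr[\tau>k]\le e^{-k^2/8n}<\delta$. For $n<n_1$ we have $\tau<n\le\sqrt{n_1n}$. Since $\Pr[\tau>k]$ is non-increasing in $k$, the conjecture follows.

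For the expectation, fix $\epsilon\le1/4$. Split the sum $\E[\tau]=\sum_{k<n}\Pr[\tau>k]$ at $n^\epsilon$ and at $n^{1-\epsilon}$:
\[
\E[\tau]\le n^\epsilon+1+\int_0^\infty e^{-(1-\epsilon)x^2/2N}\,dx+n\Pr\bigl[\tau>\lfloor n^{1-\epsilon}\rfloor\bigr].
\]
The last term tends to zero by Theorem~\ref{theorem:main}, and the integral equals $\sqrt{\pi N/(2-2\epsilon)}$. As $\epsilon$ can be arbitrarily small, the claim follows.
\end{proof}

\section{Graphs Attaining the Bound}\label{sect:sharp}

A $d$-regular graph has $N=dn/(d-2)$. It is known that the order $\sqrt n$ is attained by random regular graphs, see~\cite{Dozier}. The usual exposure calculation also gives the constant.

\begin{claim}\label{claim:sharp}
Fix $d\ge3$, and let $n\to\infty$ with $dn$ even. Choose a uniformly random simple $d$-regular graph on $n$ vertices, and start the NBRW along a uniformly random edge leaving a fixed vertex. If $k\to\infty$ and $k=o(n)$, then over the graph and the walk,
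\[
\Pr[\tau>k]=(1+o(1))\exp\left(-(1+o(1))\frac{k^2}{2N}\right).
\]
Moreover, $\E[\tau]\ge(1-o(1))\sqrt{\pi N/2}$.
\end{claim}

\begin{proof}
First work in the configuration model, and expose the pairing along the walk. Suppose that the first $t$ edges form a simple path. The next half-edge is paired with one of $dn-2t-1$ others, and $d(n-t-1)$ of these belong to unvisited vertices. So in this model the probability of $\tau>k$ is
\[
\prod_{t=0}^k\left(1-\frac{(d-2)t+d-1}{dn-2t-1}\right)=\exp\left(-(1+o(1))\frac{(d-2)k^2}{2dn}\right).
\]

For a bounded degree sequence $(a_i)$ whose sum is even and tends to infinity, the configuration model is simple with probability $e^{-\lambda-\lambda^2}+o(1)$, where $\lambda=\sum a_i(a_i-1)/(2\sum a_i)$, see~\cite{BC,Bollobas}. Given the exposed simple path, the remaining pairing is uniform. Its degree sequence differs from the original one at $o(n)$ vertices, so $\lambda$ changes by $o(1)$. The probability that it duplicates an edge of the path is $O(k/n)=o(1)$. Thus conditioning on $\tau>k$ changes the probability of simplicity by a factor $1+o(1)$, and Bayes' rule gives the first statement.

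The second statement follows by taking $k=\lfloor x\sqrt N\rfloor$ and applying Fatou's lemma to the integral over $x>0$.
\end{proof}

Some graph and starting edge do at least as well as the average. Hence the constants in Theorem~\ref{theorem:main} and Corollary~\ref{cor:AP} cannot be improved for $d$-regular graphs, for any fixed $d\ge3$. The case $d=3$, where $N=3n$, shows that the bounds in terms of $n$ are optimal as well.

\section{Observations and Open Questions}\label{sect:open}
\begin{enumerate}
\item The proof uses that $G$ is simple only to bound $\log|\dirE|$ and the logarithms of the degrees by $O(\log n)$. So Theorem~\ref{theorem:main} also holds for multigraphs with at most $n^C$ edges, with $n_0$ depending on $C$ too. Some restriction is needed, since~\cite{Bencs} gives multigraphs with $\E[\tau]=\Theta(n)$.
\item How far does the range of $k$ extend? Graphs of logarithmic girth show that a lower limit is necessary. At the other end, is there an absolute $c>0$ such that $\Pr[\tau>k]\le2e^{-ck^2/n}$ for all $k\le n$?
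\item Which sequences of graphs attain the bound~\eqref{eq:intro}? In particular, can it be attained when half of the vertices have degree three and half have degree four?
\item Dozier~\cite{Dozier} suggests studying the same problem for closed non-backtracking walks. Does an analogue of~\eqref{eq:intro} hold for them?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{ABLS} N.~Alon, I.~Benjamini, E.~Lubetzky, and S.~Sodin. Non-backtracking random walks mix faster. \emph{Commun. Contemp. Math.}, 9(4):585--603, 2007.

\bibitem{AHL} N.~Alon, S.~Hoory, and N.~Linial. The Moore bound for irregular graphs. \emph{Graphs Combin.}, 18(1):53--57, 2002.

\bibitem{Bencs} F.~Bencs, L.~A. Goldberg, M.~Jenssen, M.~Jerrum, G.~Pete, G.~Regts, and Y.~Yin. On the self-intersection time of non-backtracking random walks. arXiv:2608.09729, 2026.

\bibitem{BC} E.~A. Bender and E.~R. Canfield. The asymptotic number of labeled graphs with given degree sequences. \emph{J. Combin. Theory Ser. A}, 24(3):296--307, 1978.

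\bibitem{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.}, 43(5):2332--2373, 2015.

\bibitem{Bollobas} B.~Bollob\'as. A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. \emph{European J. Combin.}, 1(4):311--316, 1980.

\bibitem{CT} T.~M. Cover and J.~A. Thomas. \emph{Elements of Information Theory}. Wiley, 2nd edition, 2006.

\bibitem{Dozier} B.~Dozier. The birthday paradox for non-backtracking walks on regular graphs. arXiv:2608.26321, 2026.

\bibitem{EH} I.~Eisner and S.~Hoory. Entropy and the growth rate of universal covering trees. arXiv:2410.10337, 2024.

\bibitem{KV} V.~A. Kaimanovich and A.~M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11(3):457--490, 1983.

\bibitem{KMPT} J.~H. Kim, R.~Montenegro, Y.~Peres, and P.~Tetali. A birthday paradox for Markov chains with an optimal bound for collision in the Pollard rho algorithm for discrete logarithm. \emph{Ann. Appl. Probab.}, 20(2):495--521, 2010.

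\bibitem{Lawler} G.~F. Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.

\bibitem{Tao} T.~Tao. Szemer\'edi's regularity lemma revisited. \emph{Contrib. Discrete Math.}, 1(1):8--28, 2006.

\end{thebibliography}

\end{document}
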